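# Deep Potential Wells That Do Not Scatter Plane Waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** A well of constant depth, or equivalently a body of constant refractive index, is the simplest penetrable scatterer. We ask whether it can be invisible to a plane wave. In every dimension $d\ge2$ and for every sufficiently large depth, we construct wells with real-analytic boundary whose far-field pattern vanishes identically. In the plane, any finite set of incident directions can be prescribed. These wells enclose cavities, and in the plane they must: we prove that a homogeneous Lipschitz body with connected complement scatters every plane wave.

The construction has two stages. We first resolve the deep-well limit near finitely many circles and points, and solve the resulting model problem. We then pass to an exactly invisible well by means of an augmented operator and a fixed point argument.

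## 1. Introduction

### 1.1. Setup and main results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be nonempty, bounded and open. For $h>0$, consider the well of depth $h^{-2}$,
$$P_h:=-\Delta-h^{-2}\mathbf 1_\Omega .$$
Up to an additive constant, this is the operator whose bound states were studied by Hintz and Moser [HM]. We are concerned with its continuous spectrum. Given $k>0$ and $\omega\in\mathbb S^{d-1}$, there is a unique solution of
$$(P_h-k^2)u=0,\qquad u=e^{ik\omega\cdot x}+u^s,$$
with $u^s$ outgoing. In acoustic terms, $\Omega$ is a homogeneous body of refractive index $n=1+(hk)^{-2}$, and
$$\bigl(\Delta+k^2+k^2(n-1)\mathbf 1_\Omega\bigr)u=0. \tag{1.1}$$
We call $\Omega$ *invisible from the direction $\omega$* if the far-field pattern of $u^s$ vanishes identically. By Rellich's lemma, this means that $u^s$ has compact support.

Whether a homogeneous body can be invisible to a plane wave is a scattering analogue of the Pompeiu problem [VX, HV]. Our first result shows that it can.

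**Theorem 1.1 (Invisible wells).** *Let $k>0$. Let $\Theta\subset\mathbb S^{d-1}$ be a nonempty finite set if $d=2$, and a single direction if $d\ge3$. There is $h_0>0$ such that for every $h\in(0,h_0]$ there exists a nonempty bounded open set $\Omega_h\subset\mathbb R^d$ with real-analytic boundary which is invisible from every direction in $\Theta$.*

The set $\Omega_h$ consists of at most $2\#\Theta$ nested *shells* of thickness $\sim h^2$. They surround a fixed number of *grains* of diameter $\sim h$.

All translates of $\Omega_h$ are invisible as well. Thus no finite set of plane waves determines, or even detects, every homogeneous planar body of a given large index. Finiteness cannot be dropped. The far field is analytic in $\omega$, so in the plane invisibility from infinitely many directions implies invisibility from all of them. This is excluded by the uniqueness theorem for bounded potentials [BIY].

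The literature usually assumes that the complement of the body is connected. In the plane, the answer is then the opposite one.

**Theorem 1.2 (Bodies without cavities always scatter).** *Let $\Omega\subset\mathbb R^2$ be a nonempty bounded Lipschitz open set such that $\mathbb R^2\setminus\bar\Omega$ is connected. For every constant $n>0$ with $n\ne1$ in (1.1), every $k>0$ and every $\omega\in\mathbb S^1$, the far-field pattern is not identically zero.*

The proof of Theorem 1.1 adapts the scheme of [HM]. There, the limit $h\to0$ is resolved by a blow-up, model problems produce an approximate solution, and an augmented (Grushin) operator with uniform bounds turns it into an exact one. Here the unknown is the well itself.

In the first stage (§§3–4), we blow up circles at scale $h^2$ and points at scale $h$. A shell becomes an attractive $\delta$-potential of variable strength. A grain tuned near a resonance becomes a point multipole, and its strength can have either sign. The shells control all but finitely many of the conditions for invisibility, and the grains control the rest, up to the reciprocity relations.

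In the second stage (§5), we add one auxiliary unknown for each reciprocity relation and solve the nonlinear problem. Green's identity then forces the auxiliary unknowns to vanish. The main difficulty is that the far field depends on the shape in an exponentially smoothing way. We therefore continue the boundaries of all shells into the complex domain until they lie over one common circle. On that circle the linearization is a Toeplitz operator, and the estimates are uniform in $h$.

### 1.2. Related literature

Non-scattering waves are surveyed in [CV2]. Under suitable hypotheses corners always scatter [BPS], and free boundary methods show that invisibility forces regularity of the boundary [CV1, SS]. These results give no obstruction for analytic boundaries.

For plane waves, Vogelius and Xiao [VX] proved that a smooth strictly convex homogeneous planar body has at most finitely many non-scattering wave numbers for a given direction. Hovsepyan and Vogelius [HV] formulated the question as a variant of the Pompeiu problem. Their theorem, which we quote from the introduction of [WY2], says that strictly convex homogeneous planar media scatter every plane wave. It also allows a jump in the leading coefficient, which we do not treat. For equation (1.1), Theorem 1.2 removes convexity, and Theorem 1.1 shows that a topological hypothesis must remain.

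Structures with finitely many vanishing scattering coefficients or far-field values are studied in [AKLL, BCN]. Exact non-uniqueness for one plane wave was recently proved for impenetrable obstacles by Wu–Yang [WY1], Yin [Yi] and Diao–Liu–Tao [DLT], and for homogeneous penetrable media by Wu–Yang [WY2]. In those examples the common far field is nonzero. They are the closest precedents for our correction step. In particular, [Yi] deforms two nested analytic curves using estimates at the full width of an annulus, and recovers one missing equation from conservation of flux.

The use of zero-energy resonances to produce point scatterers is classical [AGHH]; see [ADFMS] for high-index particles. The description of a curve through its moments is familiar from Hele-Shaw flow [Ri]. The proof of Theorem 1.2 uses Vekua's solutions [Ve] and continuation of the Schwarz function, a strategy applied to the Pompeiu problem by Ebenfelt [Eb].

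### 1.3. Outline

In §2 we express invisibility through moments. In §3 we analyze a single shell and a single grain as $h\to0$. The model problem is solved in §4, and Theorem 1.1 is proved in §5. Theorem 1.2 is proved in §6, which is independent of §§3–5. Appendix A records the cases left open.

### 1.4. Notation

- The constants in $\lesssim$ and $\mathcal O(\cdot)$ do not depend on the small parameters $h,\epsilon,\eta$ or on the mode number $l$.
- $\mathcal A$ is the Wiener algebra of series $F=\sum_{m\in\mathbb Z}[F]_mz^m$ on the unit circle $\mathbb T$, with norm $\sum|[F]_m|$. The subspaces $\mathcal A_\pm$ contain only the modes $\pm m>0$, and $\Pi_-$ is the projection onto $\mathcal A_-$.
- $\mathcal Y$ is the real Banach space of complex $\ell^1$ sequences $(\mu_l)_{l\ge0}$ with $\mu_0\in\mathbb R$. Products carry the maximum norm.
- $\mathcal O_{\rm Lip}(\delta)$ denotes a term whose norm, and whose Lipschitz constant in the shape parameter $\beta$ of §3.1, are both $\lesssim\delta$.

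## 2. Scattering theory

By scaling we take $k=2$. Until §5.3 we work in $\mathbb R^2=\mathbb C$, with $z=|z|e^{i\theta}$. The function $G=-\frac14Y_0(2|z|)$ is real and satisfies $-(\Delta+4)G=\delta$. For $l\ge0$ put
$$E_l(z):=l!\,J_l(2|z|)e^{il\theta}=z^le_l(|z|^2),\qquad e_l(s):=\sum_{r\ge0}\frac{(-s)^r}{r!\,(l+1)_r}.$$
Then $|e_l(s)|\le e^{|s|}$, and $e_l(s)\to1$ as $l\to\infty$. The *moments* of a real compactly supported distribution $f$ are $\mathbf m(f):=(\langle f,E_l\rangle)_{l\ge0}$.

**Lemma 2.1 (Non-radiating sources).** *If $f$ is real, bounded and compactly supported, and $\mathbf m(f)=0$, then $G*f$ has compact support.*

*Proof.* For large $|z|$, Graf's addition theorem expands $G(z-\cdot)$ on $\operatorname{supp}f$ in the functions $E_l$ and $\bar E_l$. Since $f$ is real, it annihilates all of them. ∎

Set $t:=\log|z|^2$ and $t_R:=\log R^2$. We write the angular Fourier series of a real function as
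$$u=g_0(t)+2\operatorname{Re}\sum_{l\ge1}z^{-l}g_l(t), \tag{2.1}$$
and encode its Cauchy data on $|z|=R$ by $\mathbf c_R(u):=(g_l(t_R),g_l'(t_R))_{l\ge0}$. Note that
$$\Delta\bigl(z^{\pm l}g(t)\bigr)=4e^{-t}z^{\pm l}(g''\pm lg'). \tag{2.2}$$
Our bounds that are uniform in $l$ come from one formula. If $y''+ly'+Qy=0$, then
$$y(\xi)=y(0)+\kappa_l(\xi)y'(0)-\int_0^\xi\kappa_l(\xi-\xi')Q(\xi')y(\xi')\,d\xi',\qquad\kappa_l(\xi):=\int_0^\xi e^{-l\xi'}d\xi'. \tag{2.3}$$
For $\operatorname{Re}\xi\ge0$ we have $|\kappa_l(\xi)|\le|\xi|$ and $|l\kappa_l(\xi)|\le2$.

**Lemma 2.2 (Cauchy data from sources).** *For each $R>0$ there are entire functions $\phi_{R,l}\colon\mathbb C\to\mathbb C^2$, real on $\mathbb R$ and bounded uniformly in $l$ on compact subsets of $\{\operatorname{Re}t\ge t_R\}$, with the following property. If $w\in H^2\cap C^1$ is real and compactly supported, and $f=-(\Delta+4)w$, then*
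$$\mathbf c_R(w)=\Bigl(\int_{|z|>R}f\,z^l\phi_{R,l}(t)\Bigr)_{l\ge0}.$$

*Proof.* If $\phi''+l\phi'+e^t\phi=0$, then $(\Delta+4)(z^l\phi)=0$ for $z\neq0$. With $g_l$ the coefficients of $w$, Green's identity gives
$$\int_{|z|>R}f\,z^l\phi=4\pi\bigl(\phi g_l'-(\phi'+l\phi)g_l\bigr)(t_R).$$
Take the two solutions for which $4\pi(\phi,\phi'+l\phi)$ equals $(0,-1)$ and $(1,0)$ at $t_R$. The bounds follow from (2.3) and Gronwall's inequality. ∎

## 3. Resolving the components of the well

### 3.1. The shape of a shell

Fix $R\ge10$. The outer boundary of a shell is the circle $|z|=R$. Its inner boundary is described by a function $\beta=\sum_{m\ge1}\beta_mz^{-m}\in\mathcal A_-$, which is holomorphic in $|z|>1$. Put
$$\beta^\dagger(z):=\sum_{m\ge1}\bar\beta_mR^{-2m}z^m,$$
so that $\beta+\beta^\dagger$ is real on $|z|=R$.

**Lemma 3.1 (Inner boundary).** *For $\|\beta\|\le\frac14$ and all small $\eta>0$, there are an analytic Jordan curve $\Gamma\subset\{|z|<R\}$ around $\mathbb T$ and a function $\alpha$, holomorphic between $\mathbb T$ and $\Gamma$ and continuous up to both curves, such that:*

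1. *$|z|^2=R^2e^{-\eta\alpha(z)}$ on $\Gamma$, and $|\alpha-1|\le\frac12$ everywhere;*
2. *$\alpha|_{\mathbb T}=1+\beta+\beta^\dagger+\mathcal O_{\rm Lip}(\eta)$ in $\mathcal A$, and $\|\alpha-1\|_{\mathcal A}\le\frac12$;*
3. *the shell $D$ between $\Gamma$ and $\{|z|=R\}$ satisfies $\mathbf 1_D=\mathcal O_{\rm Lip}(\eta)$ in $L^1$.*

*Proof.* We seek $\Gamma=z(\mathbb T)$, where
$$z(w)=Rw\,e^{-\eta(\frac12+\psi(w))},\qquad\psi\in\mathcal A_+,\quad\|\psi\|\le\tfrac18.$$
The function
$$b(w):=\beta(z(w))=\sum_{m\ge1}\beta_m(Rw)^{-m}e^{m\eta(\frac12+\psi(w))}$$
has norm at most $\frac18$ in $\mathcal A$. The difference $b-\beta(R\,\cdot)$ has norm $\mathcal O(\eta)$ and Lipschitz constant $\mathcal O(\eta)$ in $(\beta,\psi)$. By the contraction principle, the equation $\bar\psi=\Pi_-b$ on $\mathbb T$ has a unique solution, and
$$\psi=\beta^\dagger(R\,\cdot)+\mathcal O_{\rm Lip}(\eta),\qquad(1-\Pi_-)b=\mathcal O_{\rm Lip}(\eta). \tag{3.1}$$

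Since $b$ is holomorphic and bounded in $\frac14<|w|<1$, we have $|[\psi]_m|\lesssim4^{-m}$. Hence $z(w)=Rw+\mathcal O(\eta)$ on $|w|\le3$, and $z(w)$ is univalent on $|w|\le2$. Let $w(z)$ be its inverse, and set
$$\varphi:=1+\psi-(1-\Pi_-)b,\qquad\alpha(z):=\beta(z)+\varphi(w(z)).$$
The function $\varphi$ is holomorphic in the unit disc, with $|\varphi-1|\le\frac14$. On $\Gamma$ we have $\alpha=1+\psi+\bar\psi$. This proves (1).

On $|z|\le2$, the equation $w=R^{-1}ze^{\eta(\frac12+\psi(w))}$ gives $w(z)=z/R+\mathcal O_{\rm Lip}(\eta)$. By (3.1), $\varphi\circ w=1+\beta^\dagger+\mathcal O_{\rm Lip}(\eta)$ uniformly on this disc. Cauchy's estimates give the same in $\mathcal A$, which proves (2).

Finally, the parametrizations belonging to $\beta$ and $\beta'$ have bounded speed. They are $\mathcal O(\eta)$-close to the circle and $\mathcal O(\eta\|\beta-\beta'\|)$-close to each other. This proves (3). ∎

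### 3.2. Blow-up of a circle

Let $0<\epsilon\le1$ and
$$\eta:=\epsilon h^2.$$
We resolve the shell by the coordinate $\hat t=(t_R-t)/\eta$, which we allow to be complex.

Given $c=(c_l)\in\mathcal Y^2$, let $g_l$ solve
$$g_l''-lg_l'+\bigl(1+\tfrac14h^{-2}\bigr)e^tg_l=0,\qquad(g_l,g_l')(t_R)=c_l,$$
and define $u[c]$ by (2.1). Apply (2.3) to $y(\xi)=g_l(t_R-\xi)$. For fixed $h$ it gives $|g_l(t)|\le C_he^{l|t-t_R|}|c_l|$ when $|t-t_R|\le1$. So the series converges near $\bar D$, and $u[c]$ solves $(\Delta+4+h^{-2})u=0$ there with $\mathbf c_R(u)=c$.

Since $h^{-2}\eta^2\le\eta$, formula (2.3) also gives the uniform estimate
$$|g_l(t_R-\eta\hat t)-g_l(t_R)|\lesssim\eta|c_l|,\qquad|\hat t-1|\le1. \tag{3.2}$$
With $g_l^*(t):=\overline{g_l(\bar t)}$, we have $u[c]=U(z,\log|z|^2)$, where
$$U(z,t):=g_0(t)+\sum_{l\ge1}\bigl(z^{-l}g_l(t)+z^le^{-lt}g_l^*(t)\bigr).$$
Put $U_c:=U(\cdot,t_R)\in\mathcal A$.

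**Proposition 3.2 (Moments of a shell).** *Let $\phi_l$, $l\ge0$, be holomorphic and uniformly bounded on a fixed disc around $t_R$. Let $f:=h^{-2}\mathbf 1_Du[c]$. Then $f=\mathcal O_{\rm Lip}(\epsilon)$ in $L^1$, and*
$$\Bigl(\int f\,z^l\phi_l(t)\Bigr)_l=\pi\epsilon R^2\Bigl(\phi_l(t_R)\bigl[(1+\beta+\beta^\dagger)U_c\bigr]_{-l}\Bigr)_l+\mathcal O_{\rm Lip}(\epsilon\eta)\quad\text{in }\ell^1.$$
*Both estimates hold in the operator norm with respect to $c\in\mathcal Y^2$.*

*Proof.* The first claim follows from (3.2) and Lemma 3.1(3).

For the second, let $F(z,t)$ be holomorphic for $z\ne0$ and $t\in\mathbb C$, and put $\tilde F(z,t):=\int_t^{t_R}F(z,t')e^{t'}dt'$. Then
$$\partial_{\bar z}\bigl(z^{-1}\tilde F(z,\log|z|^2)\bigr)=-F(z,\log|z|^2),$$
and $\tilde F$ vanishes on the outer circle. Stokes' theorem and Lemma 3.1(1) give
$$\int_DF(z,\log|z|^2)=\frac1{2i}\oint_\Gamma\tilde F\bigl(z,t_R-\eta\alpha(z)\bigr)\frac{dz}z.$$
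By Cauchy's theorem, $\Gamma$ may be replaced by $\mathbb T$. We apply this to each term of $Uz^l\phi_l$, after expanding $\phi_l$ in its Taylor series at $t_R$. The sums converge uniformly on $D$ and on $\mathbb T$ by (3.2). We obtain
$$\int f\,z^l\phi_l=\pi\epsilon\int_0^1\Bigl[\alpha(z)\,\bigl(Ue^t\phi_l\bigr)\bigl(z,t_R-\eta\varsigma\alpha(z)\bigr)\Bigr]_{-l}\,d\varsigma. \tag{3.3}$$

Suppose that $H$ is holomorphic on $|\hat t-1|<1$ and $|H|\le M$. Its Taylor series at $1$ shows that $\alpha\mapsto H(\alpha)$ is bounded by $2M$ and is $4M$-Lipschitz on the ball $\|\alpha-1\|_{\mathcal A}\le\frac12$. Use this for the difference between each coefficient of $U$ at $t=t_R-\eta\varsigma\hat t$ and its value at $t_R$. By (3.2) and $|e^{-lt}|\le R^{-2l}e^{2\eta l}$, that difference is $\mathcal O(\eta|c_l|)$. Summing over $l$ gives
$$U(z,t_R-\eta\varsigma\alpha)=U_c+\mathcal O_{\rm Lip}(\eta)\quad\text{in }\mathcal A.$$

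Next write $e^t\phi_l(t)=\sum_r\phi_{l,r}(t-t_R)^r$, where $|\phi_{l,r}|\le C^{r+1}$ uniformly in $l$. The term of order $r\ge1$ contributes $\mathcal O_{\rm Lip}(\epsilon(C'\eta)^r)$ in $\ell^1$ to (3.3). The term $r=0$, together with Lemma 3.1(2), gives the stated main term. ∎

### 3.3. Blow-up of a point

For a disc $B$, let $\mathcal H(B)$ be the space of bounded real solutions of $(\Delta+4)v=0$ in $B$, with the supremum norm. A *multipole* at $y$ is a functional
$$\ell(v)=\operatorname{Re}\bigl(e^{i\vartheta}\partial_z^mv(y)\bigr),\qquad m\ge1,\ \vartheta\in\mathbb R,$$
on real functions. We regard it as a real distribution.

**Proposition 3.3 (Response of a grain).** *Let $\ell$ be a multipole at the center of $B$, and let $I\subset\mathbb R\setminus\{0\}$ be a compact interval. For small $h$ and $\gamma\in I$, there is an analytic Jordan domain $C\subset B$ of diameter $\sim h$ such that*
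$$f=h^{-2}\mathbf 1_C\,(v+G*f) \tag{3.4}$$
*has a unique bounded solution $f=Kv$ for each $v\in\mathcal H(B)$. The operator $K\colon\mathcal H(B)\to\mathcal H(B)^*$ is norm continuous in $\gamma$, and $\|K-\gamma\,\ell\otimes\ell\|\to0$ as $h\to0$, uniformly for $\gamma\in I$.*

*Proof.* After a translation and a rotation, $y=0$ and $\vartheta=0$. We take $C=a\hat C$ with $\hat C$ fixed.

• *Step 1. The model problem.* Let $T$ be the operator on $L^2(\hat C)$ with kernel $-\frac1{2\pi}\log|z-z'|$, and let $\Pi$ project onto the functions of mean zero. The eigenfunctions of $\Pi T\Pi$ with eigenvalue $s^{-2}$ are the restrictions to $\hat C$ of the bounded solutions of
$$-\Delta\Phi=s^2\mathbf 1_{\hat C}\Phi\quad\text{on }\mathbb R^2.$$

For the unit disc, the angular mode $m'\ge1$ occurs when $J_{m'-1}(s)=0$, and the radial mode occurs when $J_1(s)=0$. Let $s$ be the first positive zero of $J_{m-1}$. For rational $\nu>-1$ and $r\in\mathbb N$, the functions $J_\nu$ and $J_{\nu+r}$ have no common positive zero (Bourget's hypothesis, proved by Siegel; see [Wa, §15.28]). The eigenspace is therefore spanned by $J_m(s|z|)\cos m\theta$ and $J_m(s|z|)\sin m\theta$, together with one radial function if $m=2$. Moreover $J_m>0$ on $(0,s]$.

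Now let $\hat C=\{|z|<1+\delta\cos2m\theta\}$. After pulling back to the disc, analytic perturbation theory [Ka, Ch. VII] applies. The derivatives in $\delta$ of the branches of $s^2$ are the eigenvalues of Hadamard's form
$$-s^2\int_0^{2\pi}\cos(2m\theta)\,\Phi(e^{i\theta})^2\,d\theta$$
on the eigenspace, relative to the $L^2$ norm on the disc. This form is diagonal in the above basis. Its entries are negative, positive and, for the radial function, zero.

Fix a small $\delta>0$. Then $\Pi T\Pi$ has a simple eigenvalue $\tau_0>0$ whose normalized eigenfunction $\varphi_0$ is close to a multiple of $J_m(s|z|)\cos m\theta$. By simplicity, $\varphi_0$ is even under $z\mapsto\bar z$ and odd under $z\mapsto e^{i\pi/m}z$. Furthermore
$$c_0:=\frac2{m!}\langle\varphi_0,\operatorname{Re}z^m\rangle\ne0.$$

• *Step 2. The rescaled equation.* Let $T_a$ have kernel $G(a(z-z'))$ on $\hat C$, and put $\tau:=h^2/a^2$ and $v_a(z):=v(az)$. Equation (3.4) is uniquely solvable when $\tau\notin\operatorname{spec}T_a$, and then
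$$\langle Kv,w\rangle=\langle(\tau-T_a)^{-1}v_a,w_a\rangle. \tag{3.5}$$
The expansion of $Y_0$ gives
$$T_a=T+\Lambda_a\,1\otimes1+o(1),\quad\Lambda_a\to\infty,\qquad a\partial_aT_a=-\tfrac1{2\pi}\,1\otimes1+o(1)$$
in norm as $a\to0$. Take the Schur complement with respect to the constants. It shows that $(\tau-T_a)^{-1}\to(\tau-\Pi T\Pi)^{-1}\Pi$ in norm, uniformly on a small circle around $\tau_0$.

Hence $T_a$ has exactly one eigenvalue $\tau_a$ in this circle. It is simple, $\tau_a\to\tau_0$, and its normalized eigenfunction $\varphi_a\to\varphi_0$ has the symmetries of $\varphi_0$. In particular $\langle\varphi_a,1\rangle=0$, so $a\partial_a\tau_a\to0$.

The reduced resolvent converges in norm to an operator that annihilates constants. Since $v_a=v(0)+\mathcal O(a)\|v\|$, it contributes $o(1)\|v\|\|w\|$ to (3.5). By symmetry, $\varphi_a$ pairs only with the harmonics $\cos(jm\theta)$ with $j$ odd. Taylor's theorem then gives
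$$\langle\varphi_a,v_a\rangle=a^m\bigl(c_0\ell(v)+o(1)\|v\|\bigr).$$
Thus, uniformly for $\tau\ne\tau_a$ near $\tau_0$,
$$K=\frac{a^{2m}}{\tau-\tau_a}\bigl(c_0^2\,\ell\otimes\ell+o(1)\bigr)+o(1).$$

• *Step 3. Tuning.* Determine $a$ from
$$h^2=a^2\bigl(\tau_a+c_0^2a^{2m}/\gamma\bigr).$$
For $\gamma\in I$, the derivative of the right-hand side in $a$ is $2a(\tau_0+o(1))$. So there is a unique small solution $a\sim h$, and it is continuous in $\gamma$. For this choice $\tau-\tau_a=c_0^2a^{2m}/\gamma$, which proves the proposition. ∎

## 4. Construction of an approximately invisible well

### 4.1. The model operator on the shells

Write $\Theta\cup(-\Theta)=\{\omega_1,\dots,\omega_N\}\subset\mathbb T$. The span of the plane waves $e^{i(\bar\omega_jz+\omega_j\bar z)}$ is closed under conjugation. Choose a basis of real functions $v_j=V_j(z,\bar z)$, $1\le j\le N$, with $V_j$ entire.

Fix $\sigma\ge100$ such that $\sigma|\omega_j-\omega_{j'}|\notin2\pi\mathbb Z$ for $j\ne j'$, and put
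$$R_p:=\sqrt{p\sigma},\qquad V_{jp}(z):=V_j(z,R_p^2/z),\qquad1\le p\le N.$$
Note that $V_{jp}=U_c$ for $R=R_p$ and $c=\mathbf c_{R_p}(v_j)\in\mathcal Y^2$. In view of Proposition 3.2, define
$$\mathsf S(\alpha):=\Bigl(\pi\sum_{p=1}^NR_p^2\,e_l(R_p^2)\,[\alpha_pV_{jp}]_{-l}\Bigr)_{1\le j\le N,\ l\ge0},\qquad\alpha\in\mathcal A^N.$$
For $\beta\in\mathcal A_-^N$ we form $\beta_p^\dagger$ with the radius $R_p$. Both $\mathsf S(1)$ and $L\beta:=\mathsf S(\beta+\beta^\dagger)$ lie in $\mathcal Y^N$, since their entries with $l=0$ are averages of real functions over the circles $|z|=R_p$.

**Lemma 4.1 (Ellipticity).** *The real-linear operator $L\colon\mathcal A_-^N\to\mathcal Y^N$ is Fredholm.*

*Proof.* The map $\beta\mapsto\beta^\dagger$ is compact, and $e_l(R_p^2)\to1$. Identify $\mathcal Y$ with $\mathbb R\oplus\mathcal A_-$. Up to a compact operator, $L$ is then the Toeplitz operator $\beta\mapsto\Pi_-(\mathsf V\beta)$ with symbol $\mathsf V=(\pi R_p^2V_{jp})_{j,p}$.

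In the basis of plane waves, $(V_{jp})$ is the matrix
$$\bigl(e^{i\bar\omega_jz}\,(e^{i\omega_j\sigma/z})^p\bigr)_{j,p}.$$
By the choice of $\sigma$, the numbers $e^{i\omega_j\sigma/z}$ are distinct for each $z\in\mathbb T$. Vandermonde's formula shows that $\det\mathsf V\ne0$ on $\mathbb T$, so $\mathsf V^{-1}$ has entries in $\mathcal A$.

For $F\in\mathcal A$, the commutator of $\Pi_-$ with multiplication by $F$ is a norm limit of operators of finite rank. Hence the Toeplitz operator with symbol $\mathsf V^{-1}$ is an inverse modulo compact operators. ∎

### 4.2. A Grushin problem

Let $O:=\{\frac14<|z|<\frac12\}$. Fix real functions $\chi_j\in C_c^\infty(\{|z|<\frac18\})$ with $\int\chi_jv_{j'}=\delta_{jj'}$. To a multipole $\ell$ at a point of $O$, and to a real antisymmetric matrix $A\in\mathfrak{so}(N)$, we associate the following elements of $\mathcal Y^N$:
$$\mathsf g(\ell):=\bigl(\ell(v_j)\,\mathbf m(\ell)\bigr)_j,\qquad\mathsf a(A):=\Bigl(\sum_{j'}A_{jj'}\mathbf m(\chi_{j'})\Bigr)_j.$$

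**Lemma 4.2 (Density).** *The vectors $\mathsf g(\ell)$ and $\mathsf a(A)$ span a dense subspace of $\mathcal Y^N$.*

*Proof.* A continuous functional on $\mathcal Y^N$ has the form $\operatorname{Re}\sum w_{jl}\mu_{jl}$, with $w$ bounded and $w_{j0}$ real. The functions $W_j:=\operatorname{Re}\sum_lw_{jl}E_l$ solve $(\Delta+4)W_j=0$ in the unit disc, and they determine $w$. Suppose that the functional annihilates all the given vectors, and set
$$\Xi(z,z'):=\sum_j\bigl(v_j(z)W_j(z')+W_j(z)v_j(z')\bigr).$$
Then $(\ell\otimes\ell)\Xi=0$ for every multipole $\ell$ at a point of $O$.

Let $X=\partial_z$ and $X'=\partial_{z'}$. On functions that solve the Helmholtz equation in both variables, $\partial_{\bar z}=-X^{-1}$ and $\partial_{\bar z'}=-X'^{-1}$. Let $\mathcal I$ be the space of Laurent polynomials $Q$ such that $Q(X,X')\Xi$ vanishes on the diagonal over $O$.

Since $\Xi$ is symmetric, $\mathcal I$ contains all antisymmetric Laurent polynomials. Differentiating along the diagonal shows that $\mathcal I$ is stable under multiplication by $\mathsf s:=X+X'$. With $\mathsf p:=XX'$, the functional $4\,\ell\otimes\ell$ corresponds to
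$$e^{2i\vartheta}\mathsf p^m+e^{-2i\vartheta}\mathsf p^{-m}+(-1)^m\bigl((X/X')^m+(X'/X)^m\bigr).$$
Varying $\vartheta$ and $m$, we find $\mathsf p^m\in\mathcal I$ for all $m\ne0$, and
$$X/X'+X'/X=\mathsf s^2\mathsf p^{-1}-2\in\mathcal I.$$
It follows that $1\in\mathcal I$. So $\mathcal I$ contains every $\mathsf s^r\mathsf p^m$, and these span the symmetric Laurent polynomials. All derivatives of $\Xi$ therefore vanish on the diagonal over $O$. By analyticity, $\Xi=0$.

Pairing $\Xi$ with $\chi_j\otimes\chi_{j'}$ shows that the matrix $(\int\chi_jW_{j'})$ is antisymmetric. It is also symmetric, because the functional annihilates every $\mathsf a(A)$. Hence it is zero. Pairing $\Xi$ with $\chi_j$ in the first variable now gives $W_j=0$. ∎

Given multipoles $\ell_1,\dots,\ell_M$, define the augmented operator
$$L^{\rm aug}\colon\mathcal A_-^N\times\mathbb R^M\times\mathfrak{so}(N)\to\mathcal Y^N,\qquad L^{\rm aug}(\beta,\gamma,A):=L\beta+\sum_\nu\gamma_\nu\mathsf g(\ell_\nu)+\mathsf a(A).$$

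**Proposition 4.3 (Solution of the model problem).** *There are multipoles $\ell_1,\dots,\ell_M$ at distinct points of $O$ such that $L^{\rm aug}$ has a bounded right inverse, and such that*
$$\mathsf S(1)+L^{\rm aug}\mathbf x^0=0$$
*for some $\mathbf x^0=(\beta^0,\gamma^0,A^0)$ with $\|\beta^0\|<\frac18$ and all $\gamma^0_\nu\ne0$.*

*Proof.* By Lemmas 4.1 and 4.2, finitely many $\mathsf g(\ell)$ and the range of $\mathsf a$ span the finite-dimensional space $\mathcal Y^N/\operatorname{ran}L$. Since $\mathsf g(\ell)$ is continuous in the base point of $\ell$, we may move the base points slightly to make them distinct. We also add a second, slightly displaced copy of the whole family. The resulting operator is Fredholm and surjective, and it stays surjective when any one multipole is deleted. Let $C$ be the norm of a right inverse.

By Lemma 4.2, some finite combination of further vectors $\mathsf g(\ell)$ and an $\mathsf a(A)$ lies at distance less than $(8C)^{-1}$ from $-\mathsf S(1)$. We may again take all base points distinct. Add these multipoles to the family, and remove the remaining error with the right inverse. This gives a solution with $\|\beta\|<\frac18$.

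No coordinate $\gamma_\nu$ is constant on the affine space of solutions, because deleting $\ell_\nu$ preserves surjectivity. Hence there are nearby solutions with all $\gamma_\nu\ne0$. ∎

## 5. Correcting the approximate solution to an invisible well

Fix the data of Proposition 4.3 and a right inverse $\mathsf R$ of $L^{\rm aug}$. Choose discs $B_\nu\Subset O$ with disjoint closures, centered at the base points of the $\ell_\nu$. Let $\mathcal B$ be a closed ball around $\mathbf x^0$ on which $\|\beta\|\le\frac14$ and all $\gamma_\nu\ne0$. We will choose first $\epsilon$ and then $h$ small.

### 5.1. Uniform estimates for the augmented moment map

For $\mathbf x=(\beta,\gamma,A)\in\mathcal B$, let $D_p$ be the shell of Lemma 3.1 with radius $R_p$, shape $\beta_p$ and $\eta=\epsilon h^2$. Let $C_\nu\subset B_\nu$ be the grain of Proposition 3.3 with multipole $\ell_\nu$ and strength $\epsilon\gamma_\nu$. There is $h_0(\epsilon)\in(0,1]$ such that for $h\le h_0(\epsilon)$ the response operators satisfy
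$$\|K_\nu-\epsilon\gamma_\nu\,\ell_\nu\otimes\ell_\nu\|\le\epsilon^2 \tag{5.1}$$
throughout $\mathcal B$. The well is
$$\Omega_h(\mathbf x):=\bigcup_pD_p\cup\bigcup_\nu C_\nu.$$

For each $j$ we now define a real source
$$f_j=f_j^{\rm aux}+\sum_pf_{jp}+\sum_\nu f_j^\nu,\qquad f_j^{\rm aux}:=\epsilon\sum_{j'}A_{jj'}\chi_{j'}.$$

On the shells we proceed from the outside in. For $p=N,N-1,\dots,1$, put
$$c_{jp}:=\mathbf c_{R_p}(v_j)+\sum_{p'>p}\Bigl(\int f_{jp'}\,z^l\phi_{R_p,l}(t)\Bigr)_l,\qquad f_{jp}:=h^{-2}\mathbf 1_{D_p}u[c_{jp}]. \tag{5.2}$$
Lemma 2.2 allows us to apply Proposition 3.2 to these integrals. By induction,
$$c_{jp}=\mathbf c_{R_p}(v_j)+\mathcal O_{\rm Lip}(\epsilon)\ \text{ in }\mathcal Y^2,\qquad f_{jp}=\mathcal O_{\rm Lip}(\epsilon)\ \text{ in }L^1. \tag{5.3}$$

On the grains we put $f_j^\nu:=K_\nu w_j^\nu$, where the fields $w_j^\nu\in\mathcal H(B_\nu)$ solve
$$w_j^\nu=v_j+G*\Bigl(f_j^{\rm aux}+\sum_pf_{jp}\Bigr)+\sum_{\nu'\ne\nu}G*K_{\nu'}w_j^{\nu'}. \tag{5.4}$$
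For $z\in B_\nu$ and $\nu'\ne\nu$, the function $G(z-\cdot)$ is bounded in $\mathcal H(B_{\nu'})$. By (5.1), the last term of (5.4) is thus an operator of norm $\mathcal O(\epsilon)$, and it does not depend on $\beta$. A Neumann series solves (5.4), and (5.3) gives $w_j^\nu=v_j+\mathcal O_{\rm Lip}(\epsilon)$. Consequently
$$f_j^\nu=\epsilon\gamma_\nu\,\ell_\nu(v_j)\,\ell_\nu+\mathcal O_{\rm Lip}(\epsilon^2)\quad\text{in }\mathcal H(B_\nu)^*. \tag{5.5}$$

**Proposition 5.1 (Approximation by the model).** *For small $\epsilon$ and $h\le h_0(\epsilon)$, the map $\mathcal M(\mathbf x):=\epsilon^{-1}(\mathbf m(f_j))_j$ is continuous from $\mathcal B$ to $\mathcal Y^N$, and*
$$\mathcal M(\mathbf x)=L^{\rm aug}(\mathbf x-\mathbf x^0)+\mathcal E(\mathbf x),\qquad\mathcal E=\mathcal O_{\rm Lip}(\epsilon).$$

*Proof.* Apply Proposition 3.2 with $\phi_l(t)=e_l(e^t)$, and use (5.3) and $\eta\le\epsilon$. The shells contribute $\mathsf S(1)+L\beta+\mathcal O_{\rm Lip}(\epsilon)$ to $\mathcal M$. Since $|E_l|\lesssim2^{-l}$ on $B_\nu$, formula (5.5) shows that the grains contribute $\sum\gamma_\nu\mathsf g(\ell_\nu)+\mathcal O_{\rm Lip}(\epsilon)$. The auxiliary sources contribute $\mathsf a(A)$. Now use $\mathsf S(1)=-L^{\rm aug}\mathbf x^0$. Continuity in $\gamma$ follows from that of the $K_\nu$. ∎

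### 5.2. Proof of Theorem 1.1 in the plane

• *Step 1. A fixed point.* For small $\epsilon$, the continuous map $\mathbf x\mapsto\mathbf x^0-\mathsf R\mathcal E(\mathbf x)$ sends $\mathcal B$ into itself. Its $\beta$-component is a contraction in $\beta$, uniformly in $(\gamma,A)$. That component therefore has a unique fixed point $\beta(\gamma,A)$, which is continuous in $(\gamma,A)$. Brouwer's theorem in the finite-dimensional variables $(\gamma,A)$ gives a fixed point $\mathbf x$ of the whole map. At this point $\mathcal M(\mathbf x)=0$.

• *Step 2. The total fields.* Put $u_j:=v_j+G*f_j$. Since $f_j$ is bounded, $u_j\in H^2_{\rm loc}\cap C^1$. By Lemma 2.1, $u_j-v_j$ has compact support. By (3.4) and (5.4), $f_j=h^{-2}u_j$ on each grain.

Lemma 2.2 and (5.2) give $\mathbf c_{R_p}(u_j)=c_{jp}$. In $D_p$, both $-(\Delta+4)u_j$ and $-(\Delta+4)u[c_{jp}]$ equal $h^{-2}u[c_{jp}]$. Thus $u_j-u[c_{jp}]$ solves the Helmholtz equation in $D_p$ and has zero Cauchy data on the outer circle. It vanishes by unique continuation, so $f_j=h^{-2}u_j$ on each shell too. For the well $\Omega_h(\mathbf x)$ we conclude that
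$$(P_h-4)u_j=\epsilon\sum_{j'}A_{jj'}\chi_{j'}. \tag{5.6}$$

• *Step 3. The auxiliary unknowns vanish.* Let $\mathsf B_{jj'}:=\int\chi_ju_{j'}$. Then
$$\mathsf B_{jj'}=\delta_{jj'}+\int f_{j'}\,(G*\chi_j)=\delta_{jj'}+\mathcal O(\epsilon)$$
by (5.3) and (5.5), since $G*\chi_j$ is bounded and belongs to each $\mathcal H(B_\nu)$.

Apply Green's identity to $u_j$ and $u_{j'}$ on a large disc. The boundary term is that of the entire solutions $v_j$ and $v_{j'}$, so it is zero. By (5.6), the matrix $A\mathsf B$ is symmetric. Since $A^\top=-A$, this says $A\mathsf B+\mathsf B^\top A=0$. Hence $2\|A\|\le C\epsilon\|A\|$, and $A=0$ for small $\epsilon$.

Fix such an $\epsilon$. For every $h\le h_0(\epsilon)$ we have found solutions of $(P_h-4)u_j=0$ that equal $v_j$ outside a compact set. Their linear combinations are the total fields of the prescribed plane waves. ∎

### 5.3. Proof of Theorem 1.1 in higher dimensions

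Let $d\ge3$ and $\lambda:=(d-2)/2$, and let the incident direction be the $x_1$-axis. We take $N=2$, $v_1=\cos2x_1$ and $v_2=\sin2x_1$.

All sets and functions are now rotationally symmetric about this axis. We regard them as conjugation-invariant objects in the plane of $z=x_1\pm i|x'|$. The sequences in $\mathcal Y$ and the coefficients of $\beta$ are taken to be real. By uniqueness in Lemma 3.1, $\Gamma$ is symmetric, so it generates an analytic hypersurface. We let $G$ be the real part of the outgoing fundamental solution. Four parts of the proof have to be adjusted.

• *Zonal harmonics.* Let $b_r:=(\lambda)_r/r!$, and let $Z_l:=b_l^{-1}C_l^\lambda(\cos\theta)$, where $C_l^\lambda$ is the Gegenbauer polynomial. By [DLMF, (18.5.11), (18.18.16)], we have $Z_l=e^{-il\theta}F_l(e^{2i\theta})$, and the coefficient of $Z_l$ in an even function $u(\theta)$ is $\frac1{2\pi}\int_{-\pi}^\pi u\,e^{il\theta}H_l(e^{2i\theta})\,d\theta$. Here
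$$F_l(\zeta)=\sum_{r=0}^l\frac{b_rb_{l-r}}{b_l}\zeta^r,\qquad H_l(\zeta)=1+\sum_{r\ge1}\frac{(-\lambda)_r}{r!}\,\frac{l+2r}{l+r}\,\frac{(l+1)_r}{(l+\lambda+1)_r}\,\zeta^r.$$
Since $b_r\sim(1+r)^{\lambda-1}$, the coefficients of $F_l$ grow at most polynomially in $r$, uniformly in $l$. Those of $H_l$ are dominated by the summable sequence $2|(-\lambda)_r|/r!$. Moreover $H_l\to(1-\zeta)^\lambda$ coefficientwise.

Replace (2.1) by
$$|z|^{2\lambda}u=\sum_{l\ge0}z^{-l}F_l(z^2e^{-t})\,g_l(t).$$
Replace each test function $z^l\phi$ by $2\pi\|Z_l\|^{-2}_{L^2(\mathbb S^{d-1})}|x|^lZ_l\,\phi$. Its integral against $f$ over $\mathbb R^d$ equals
$$\int_{\mathbb C}|z|^{2\lambda}f\;z^lH_l(z^2e^{-t})\,\phi(t).$$
The radial equations, the functions $e_l$ and the Green's identity in Lemma 2.2 keep their form, with $l$ replaced by $l+\lambda$. The bound on $E_l$ acquires a harmless power of $1+l$. Lemma 2.1 again follows from the addition theorem.

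• *Shells.* In Proposition 3.2, take $U=\sum z^{-l}F_l(z^2e^{-t})g_l(t)$, and insert the factor $H_l(z^2e^{-t})$ in (3.3). The termwise derivation is valid because the series converge absolutely on $D$ and on $\mathbb T$.

For $|z|\le2$ and $t$ near $t_R$ we have $|z^2e^{-t}|\le\frac12$. So $F_l$ and $H_l$ are holomorphic and uniformly bounded there. Expanding in $z^2$ as well as in $t-t_R$ gives the same estimates. The main term becomes
$$\pi\epsilon R^2\phi_l(t_R)\bigl[(1+\beta+\beta^\dagger)\,U_c\,H_l(z^2/R^2)\bigr]_{-l}.$$
For the incident fields, $U_c=R_p^{2\lambda}V_{jp}$. The $p$-th column of the symbol in Lemma 4.1 is therefore multiplied by $R_p^{2\lambda}(1-z^2/R_p^2)^\lambda$, which does not vanish on $\mathbb T$.

• *Grains.* A multipole of order $m\ge0$ at a point $y$ of the axis is now the coefficient of $E_m(\cdot-y)$ in the expansion of $v$ around $y$. Let $\hat C$ be the unit ball, and let $T_a$ have kernel $a^{d-2}G(a(x-x'))$, acting on symmetric functions. Then $T_a$ converges in norm to the Newtonian potential operator, and $a\partial_aT_a\to0$.

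The limit has eigenvalues $s^{-2}$ of zonal degree $m$ when $J_{m+\lambda-1}(s)=0$. They are simple by the theorem of Bourget and Siegel. For the first zero, the radial profile is positive, so $\langle\varphi_a,v_a\rangle=a^m(c_0+o(1))\ell(v)$ with $c_0\ne0$. The right-hand side of (3.5) acquires the factor $a^{d-2}$, which makes the reduced resolvent negligible. The choice $\tau-\tau_a=c_0^2a^{2m+d-2}/\gamma$ proves Proposition 3.3.

• *Density.* On the axis, $E_m$ vanishes at the origin to order exactly $m$. Hence a symmetric solution is determined by its restriction to the axis, and $\ell(v)=Q_m(\partial_1)v(y)$ for a polynomial $Q_m$ of degree $m$ that does not depend on $y$.

In Lemma 4.2, restrict $\Xi$ to the axis in both variables, and let $X$ and $X'$ be the two axial derivatives. Let $\mathcal I$ be the corresponding space of ordinary polynomials. It contains $\mathsf s^rQ_m(X)Q_m(X')$, whose part of highest degree is a nonzero multiple of $\mathsf s^r\mathsf p^m$. By induction on the degree, $\mathcal I$ contains all symmetric polynomials. So again $\Xi=0$.

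With these changes, Proposition 4.3 and §§5.1–5.2 apply as written. ∎

## 6. Wells without cavities

We now prove Theorem 1.2. Take $k=2$ and $\omega=1$, so that the incident wave is $u^i=e^{i(z+\bar z)}$. Suppose that the far field vanishes. Then $u^s=0$ outside $\bar\Omega$, because the exterior is connected.

We use the following result [CV1, Theorem 2.1]. If a Lipschitz body with a positive analytic index does not scatter $u^i$, then its boundary is real analytic near every point where $(n-1)u^i\ne0$. Passing to one component, we may thus assume that $\Omega$ is bounded by an analytic Jordan curve $\Gamma$. Let $S$ be its Schwarz function, which is holomorphic near $\Gamma$ and equals $\bar z$ on $\Gamma$.

We have $u^s\in H_0^2(\Omega)$ and $(\Delta+4n)u^s=-4(n-1)u^i$ in $\Omega$. Integrating by parts, and also taking complex conjugates, we obtain
$$\int_\Omega e^{\pm i(z+\bar z)}\,W=0\quad\text{whenever }(\Delta+4n)W=0\text{ on }\mathbb R^2. \tag{6.1}$$
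We will deduce that $S$ extends holomorphically to $\Omega$. This is impossible, since
$$\oint_\Gamma S\,dz=\oint_\Gamma\bar z\,dz=2i|\Omega|\ne0.$$

### 6.1. A Volterra equation for the Schwarz function

Put $y_\pm(z):=e^{\pm i(z+S(z))}$, and define
$$\mathcal P^\pm_r(\zeta):=\sum_{j=0}^r(\pm i)^{r-j}\frac{\zeta^j}{j!},\qquad\mathcal K_\pm(\xi,\zeta):=\sum_{r\ge1}\frac{n^r\xi^{r-1}}{(r-1)!}\,\mathcal P_r^\pm(\zeta).$$
Since $|\mathcal P_r^\pm(\zeta)|\le(1+|\zeta|)^r$, the kernels are entire, and
$$|\partial_\xi^j\mathcal K_\pm(\xi,\zeta)|\le\bigl(n(1+|\zeta|)\bigr)^{j+1}e^{n|\xi|(1+|\zeta|)},\qquad j=0,1. \tag{6.2}$$

**Lemma 6.1 (Integral equations).** *There are a point $z_1\in\Omega$ arbitrarily close to $\Gamma$ and functions $\Phi_\pm$, holomorphic in all of $\Omega$, such that near $z_1$*
$$y_\pm(z)+\int_{z_1}^z\mathcal K_\pm\bigl(z-z',S(z')\bigr)\,y_\pm(z')\,dz'=\Phi_\pm(z). \tag{6.3}$$

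*Proof.* Fix $z_0\in\Gamma$, and let $\mathsf I$ denote the antiderivative that vanishes at $z_0$. For a polynomial $F$, the function
$$W=\sum_{r\ge0}\frac{(-n\bar z)^r}{r!}\,\mathsf I^rF(z)$$
solves $(\Delta+4n)W=0$. We have $\partial_\zeta(e^{\pm i\zeta}\mathcal P_r^\pm)=\pm ie^{\pm i\zeta}\zeta^r/r!$. Thus (6.1) and Stokes' theorem give
$$\oint_\Gamma\sum_{r\ge0}(-n)^r\,\mathcal P_r^\pm(S)\,y_\pm\,\mathsf I^rF\,dz=0.$$
For $r\ge1$, write $\mathsf I^rF(z)=\int_{z_0}^z\frac{(z-z')^{r-1}}{(r-1)!}F(z')\,dz'$, integrating counterclockwise along $\Gamma$. Exchanging the order of integration yields $\oint_\Gamma\Psi_\pm F\,dz=0$, where
$$\Psi_\pm(z):=y_\pm(z)+\int_{z_0}^z\mathcal K_\pm\bigl(z-z',S(z')\bigr)\,y_\pm(z')\,dz',$$
and this last integral runs clockwise along $\Gamma$.

Since $F$ is arbitrary, the Cauchy integral of $\Psi_\pm$ vanishes outside $\bar\Omega$. By the jump formula, it defines a holomorphic function in $\Omega$ with boundary values $\Psi_\pm$ on $\Gamma\setminus\{z_0\}$. Near a point of $\Gamma\setminus\{z_0\}$, the formula for $\Psi_\pm$ is holomorphic, so it agrees with that function on the inner side. Choose $z_1\in\Omega$ in such a neighborhood. The part of the integral from $z_0$ to $z_1$ is entire in $z$, and we absorb it into $\Phi_\pm$. ∎

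### 6.2. Proof of Theorem 1.2

Let $\varphi$ map the unit disc conformally onto $\Omega$, with $\varphi(0)=z_1$. Let $r_*>0$ be the radius of convergence of $s:=S\circ\varphi$ at $0$, and suppose that $r_*<1$. The equations (6.3) persist on $\varphi(\{|w|<r_*\})$, and we integrate along the images of radii. The constants below may depend on $r_*$.

• *Step 1. The imaginary part.* For $r<r_*$ put
$$M(r,\theta):=1+\sup_{\rho\le r}|s(\rho e^{i\theta})|,\qquad\Lambda(r,\theta):=\int_0^rM(\rho,\theta)\,d\rho.$$
Fix $\theta$, and let $z=\varphi(re^{i\theta})$ and $z'=\varphi(\rho e^{i\theta})$ with $\rho\le r$. Since $M$ is nondecreasing,
$$|z-z'|\,(1+|S(z')|)\le C(r-\rho)M(\rho)\le C\bigl(\Lambda(r)-\Lambda(\rho)\bigr).$$
By (6.2) and (6.3), the function $q(r):=e^{-C\Lambda(r)}|y_\pm(z)|$ satisfies $q(r)\le C+C\int_0^rMq$. Gronwall's inequality gives $|y_\pm(z)|\le Ce^{2C\Lambda(r)}$. Using both signs, we obtain
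$$|\operatorname{Im}s(re^{i\theta})|\le C+C\Lambda(r,\theta). \tag{6.4}$$

• *Step 2. Boundedness.* We use the Hardy–Littlewood radial maximal theorem and M. Riesz's theorem on conjugate functions [Du], both in $L^4(d\theta)$. Together with (6.4), they give
$$\|M(r,\cdot)\|_{L^4}\le C+C\|\operatorname{Im}s(re^{i\cdot})\|_{L^4}\le C+C\int_0^r\|M(\rho,\cdot)\|_{L^4}\,d\rho.$$
By Gronwall's inequality, $s$ belongs to the Hardy space $H^4$ of the disc $|w|<r_*$. Hence $M(r,\theta)\le C(r_*-r)^{-1/4}$.

It follows that $\Lambda$ and $\int_0^rM^2$ are bounded. So $y_+$ and $y_-=1/y_+$ are bounded, and so is the exponential factor in (6.2) along each path. Differentiating (6.3) gives $|y_+'|\le CM$. Since $S'=-1-iy_+'/y_+$, we get $|s'(w)|\le C(r_*-|w|)^{-1/4}$. Therefore $s$ is bounded on $|w|<r_*$.

• *Step 3. Continuation.* Let $z_2=\varphi(w_2)$ with $|w_2|<r_*$, and split the integral in (6.3) at $z_2$. Near $z_2$,
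$$y_+(z)=\tilde\Phi(z)-\int_{z_2}^z\mathcal K_+\bigl(z-z',S(z')\bigr)\,y_+(z')\,dz',\qquad S(z)=S(z_2)-(z-z_2)-i\log\frac{y_+(z)}{y_+(z_2)}.$$
By Step 2, $\tilde\Phi$ is holomorphic and bounded on a disc around $z_2$, with radius and bound independent of $w_2$. Also $\tilde\Phi(z_2)=y_+(z_2)$, and $S(z_2)$ and $y_+(z_2)^{\pm1}$ are bounded independently of $w_2$.

On a smaller disc of fixed radius, the right-hand side of the first equation is thus a contraction on the set of holomorphic functions with $|y_+/y_+(z_2)-1|\le\frac12$. By uniqueness, its fixed point extends the given germ. So the radius of convergence of $s$ at $w_2$ is bounded below, independently of $w_2$. Then $s$ has no singular point on $|w|=r_*$, contrary to the definition of $r_*$.

Hence $r_*\ge1$, and $S$ continues holomorphically from $z_1$ to all of $\Omega$. The continuation agrees with the Schwarz function on a connected inner collar of $\Gamma$. This is the contradiction announced after (6.1). ∎

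## Appendix A. Some remarks on the remaining cases

Theorem 1.1 needs a large index, because the grains must be resonant while being much smaller than the wavelength. For $d\ge3$ it uses rotational symmetry, which restricts it to one direction and its opposite. The proof of Theorem 1.2 is confined to the plane. We do not know the answers to the following.

**Question.** Is there an invisible homogeneous body for every index $n\ne1$? For $d\ge3$, can any finite set of directions be prescribed, and does every homogeneous body with connected complement scatter every plane wave?
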